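# A 7/5-Approximation for Steiner and Weighted Tree Augmentation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time 7/5-approximation for the Steiner Tree Augmentation Problem with arbitrary nonnegative link costs. The best previous ratio was $1.5+\varepsilon$. The result also improves the best ratio for the special case of Weighted Tree Augmentation, which was $1.49$.

## 1. Introduction

In the Steiner Tree Augmentation Problem (STAP) we are given a graph $(V,L)$ whose edges, called *links*, have nonnegative rational costs, and a tree $T$ on a set of *terminals* $R\subseteq V$. We seek a cheapest $F\subseteq L$ such that $T+F$ has two edge-disjoint paths between every two terminals. Weighted Tree Augmentation (WTAP) is the case $R=V$. We assume the instance is feasible and write OPT for its optimum.

**Previous results.**

- For STAP, the best known ratio is $1.5+\varepsilon$, due to Ravi, Zhang and Zlatin [RZZ]. Their algorithm extends the local search of Traub and Zenklusen [TZ] for WTAP.
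- For WTAP, the best known ratio is $1.49$, by a randomized algorithm of Cohen-Addad, Drygala, Klein and Svensson [CDKS].
- For unit costs and $R=V$, the ratio $1.393$ is known [CTZ], and a recent preprint [P] claims $4/3$. We do not improve this special case.

**Theorem 1.** STAP, and hence WTAP, has a deterministic polynomial-time $7/5$-approximation algorithm.

For odd $k$, augmenting a $k$-edge-connected graph to be $(k+1)$-edge-connected reduces to STAP, with or without Steiner nodes (see [RZZ]). The ratio $7/5$ therefore holds for that problem too. The exponent of our running time is a very large constant.

**Outline.** We first reduce to trees in which only the root has large degree and a near-optimal solution covers each edge a bounded number of times. We split the cost of that solution as $I+C$, where $C$ pays for connections between different subtrees of the root. A matching algorithm achieves $2I+C$.

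The main new ingredient is a rounding algorithm that achieves $1.346\,I+1.434\,C$. The subtrees of the root sample local solutions in random order. When a subtree samples a connection to a neighbour, it also samples the part of the neighbour's solution that depends on that connection. Anything made redundant by earlier samples is not bought.

**Credit for ideas.** Balancing a matching-type algorithm against subtree-by-subtree rounding goes back to [Adj, FGKS]. The paper [CDKS] does this for general weights, using consistent local distributions and a split of each vertex's children into correlated and uncorrelated ones. Our reduction and LP are inspired by it. Savings between the samples of different subtrees are exploited in [GKZ, CTZ, CDKS]. Our labels are a form of the dependency structure of [CN, TZ], and the Euler-tour witnesses come from [RZZ]. Lemma 4 parallels the structure of terminal backup solutions [AK].

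## 2. Preliminaries

A link set *covers* a tree edge $e$ if it connects two terminals on different sides of $e$. It is feasible exactly when it covers all of $E(T)$.

We will contract tree edges while leaving $(V,L)$ unchanged. Thus each terminal *sits at* a tree vertex, and several may sit at the same one. Contracting other edges does not affect whether $e$ is covered.

Root $T$. The *root path* of a vertex or edge is the path from it to the root. Write $e\succeq f$ if the edge $e$ is on the root path of the edge $f$, allowing $e=f$. An *antichain* is a set of pairwise incomparable edges. A *vertical path* is a subpath of a root path.

Fix $\varepsilon=10^{-4}$ and $\gamma=2^{1/\varepsilon}$. All distances are shortest-path distances in $(V,L)$.

A **piece** is a pair $\pi=(H,Q)$ of the following form.

- $Q$ is a tree with at most $\gamma$ leaves and at most $2\gamma$ nodes. Its nodes are mapped to $V$, with repetitions allowed, and its leaves are mapped to terminals. An edge of $Q$ costs the distance between its ends, which must be finite. The total cost is $c(\pi)$.
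- $H$ is a nonempty connected subset of $\operatorname{span}(Q)$, the set of tree edges that separate two leaves of $Q$.

There are polynomially many pieces. Buying a shortest path for each edge of $Q$ covers $H$. We say that $\pi$ *contains* the edges of $H$.

A *cover* is a family of pieces that together contain every tree edge. The *load* of an edge is the number of pieces containing it. Let $\tau$ be the minimum cost of a cover of the input tree. For any instance with tree $T'$, let $\tau_K(T')$ be the minimum cost of a cover with all loads at most $K$.

We use the theorem of Borchers and Du [BD]. It says that a tree connecting a terminal set $A$ in a metric can be replaced, at $1+\varepsilon$ times the cost, by trees with at most $\gamma$ leaves each, whose leaf sets form a connected hypergraph on $A$. Apply this to each connected component of an optimal solution and suppress nodes of degree two. A tree edge separating $A$ separates one of the leaf sets, so
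$$\tau\le(1+\varepsilon)\,\mathrm{OPT}.\tag{1}$$

For a vertical path $P$, let $w(P)$ be the least distance between two terminals whose tree path contains $P$. When $w(P)$ is finite, we regard $P$ as a piece of that cost.

In any piece, $H$ has at most $\gamma$ leaves. So it has at most $\gamma$ edges in any antichain, and it is a union of at most $\gamma$ vertical paths. Each such path $P$ lies on the tree path between two leaves of $Q$, so $w(P)\le c(\pi)$.

The incidence matrix of edges and vertical paths is a network matrix, and hence totally unimodular. This gives the following fact.

> **(V)** Let $x\ge0$ be a weighting of the pieces. Suppose the pieces containing each edge of $Y\subseteq E(T)$ have total weight at least $k$. Then a cheapest family of vertical paths covering $Y$ costs at most $\gamma\,c(x)/k$. It can be found in polynomial time.

Compute a cheapest cover $U$ of $T$ by vertical paths. Process its paths in order of increasing depth of their top vertices, and remove already covered edges from each. This only removes top segments. So we may assume that $U$ **partitions** $E(T)$ into vertical paths, with
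$$\tau\le w(U)\le\gamma\tau.$$
The highest edge $t_u$ of a path $u\in U$ is called a *top edge*. After a contraction, $U$ still gives such a partition, and the old costs $w(u)$ remain valid upper bounds.

## 3. Reduction to bounded load and degree

**Lemma 2.** There is a constant $K_0$ for which the following can be computed in polynomial time: a list of sets $Y\subseteq E(T)$, each with a link set of cost at most $\varepsilon\tau$ covering it, such that $\tau_{K_0}(T/Y)\le(1+\varepsilon)\tau$ for at least one $Y$ in the list.

*Proof.* If $w(U)=0$, take $Y=E(T)$. Otherwise put
$$k=\gamma^2/\varepsilon,\qquad \delta=\varepsilon/(3\gamma),\qquad \delta'=\delta^2/(\gamma k).$$
Let $X$ be the set of weightings $x\ge0$ of the pieces with $c(x)\le w(U)$.

Fix $x\in X$. Let $Y_x$ consist of the edges whose containing pieces have total weight at least $k$. By (V), we can cover $Y_x$ at cost at most $\varepsilon\tau$. In Steps 1 and 2 we work in $T/Y_x$.

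*Step 1: a linear penalty.* For $e\succeq f$, let $m(e,f)$ be the $x$-weight of the pieces containing both $e$ and $f$. It can only decrease when the vertical path from $e$ to $f$ is extended. For an antichain $W$ below $e$,
$$\sum_{f\in W}m(e,f)\le\gamma k.\tag{2}$$

We *mark* some edges and give each a threshold.

- Every top edge is marked, with threshold $\delta$.
- Suppose $v$ is an internal vertex of $u\in U$, and a top edge $t$ with $m(t_u,t)\ge\delta$ hangs from $v$. Then the edge of $u$ just below $v$ is marked, with threshold $\delta'$.

By (2), each $u$ has at most $\gamma k/\delta$ marks of the second kind. So the thresholds on $u$ sum to at most $2\delta$.

A piece *violates* a marked edge $f$ if it contains $f$ and an edge $e\succeq f$ for which $m(e,f)$ is below the threshold of $f$. All violators of $f$ contain $f$ and the lowest such $e$. Their total weight is therefore below the threshold of $f$.

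To *trim* a piece, delete from $H$ every edge it violates, together with everything below that edge. What remains is connected or empty. Let $\operatorname{pen}_x(\pi)$ be the total cost of the paths of $U$ that meet the deleted part.

If $u$ meets the deleted part of $\pi$, then $\pi$ violates a marked edge of $u$. Indeed, suppose the responsible violated edge $f$ is not on $u$. Then $\pi$ contains $t_u$, which lies below $f$, and $m(e,t_u)\le m(e,f)<\delta$. Consequently,
$$\operatorname{pen}_x\cdot\,x\le2\delta\,w(U).\tag{3}$$

*Step 2: trimming bounds the load.* Let $x^*$ be the incidence vector of an optimal cover of $T$. We claim that
$$\tau_{K_0}(T/Y_x)\le\tau+\operatorname{pen}_x\cdot\,x^*,\qquad K_0=2+\lceil\gamma k/\delta'\rceil.\tag{4}$$

Trim every piece of this cover. Then, as long as some trimmed piece has a $\succeq$-minimal edge that lies in another trimmed piece, delete that edge from the first piece. Finally add the paths of $U$ that meet a part removed by trimming. The result is a cover of the claimed cost, and the added paths contribute at most one to any load.

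Fix an edge $e$, lying on $u_0\in U$. In each trimmed piece $\pi_i$ containing $e$, choose a minimal edge $g_i\preceq e$. No other trimmed piece contains $g_i$, so the $g_i$ are pairwise incomparable. At most one of them lies on $u_0$; discard that index. For every remaining $i$, the path from $e$ to $g_i$ contains a top edge. Let $f_i$ be its lowest marked edge. Since $f_i$ survived trimming, $m(e,f_i)\ge\delta'$.

Suppose $f_i\succeq f_j$ for some $i\ne j$. The paths to $g_i$ and $g_j$ then split at a vertex $v$ below $f_i$. The first path has no marked edge below $f_i$, so $f_i$ and $g_i$ lie on the same path $u\ne u_0$ of $U$. The second path contains $t_u$ and leaves $v$ along a top edge $t$. Since $t$ survived trimming, $m(t_u,t)\ge\delta$. But then the edge of $u$ just below $v$ is marked, contradicting the choice of $f_i$.

So the $f_i$ are distinct and form an antichain. By (2) there are at most $\gamma k/\delta'$ of them, which proves (4).

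*Step 3: the list.* Consider the system
$$y\in X,\qquad \operatorname{pen}_x\cdot\,y\ge3\delta\,w(U)\quad\text{for all }x\in X.$$
The penalty coefficients are subset sums of the numbers $w(u)$. So the system has finitely many distinct inequalities, each of polynomial encoding length. For any rational $y$ we can find a violated inequality in polynomial time: either $y\notin X$, or by (3) we can take $x=y$.

The ellipsoid method [GLS, Chapter 6] therefore finds polynomially many points $x$ whose inequalities already have no common solution in $X$. Output the corresponding sets $Y_x$. Since $x^*\in X$, one of these points satisfies $\operatorname{pen}_x\cdot\,x^*<3\delta\,w(U)\le\varepsilon\tau$. Now apply (4). ∎

Call an instance *$\Delta$-bounded* if every non-root vertex has at most $\Delta$ children.

**Lemma 3.** There is a constant $\Delta$ with the following property. For any $T'=T/Y$, we can partition $E(T')$ into subtrees in polynomial time, so that the instances $T_j$ obtained by contracting everything outside one part are $\Delta$-bounded and
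$$\sum_j\tau_{K_0+1}(T_j)\le\tau_{K_0}(T')+\varepsilon\tau.$$

*Proof.* Give each top edge $t_u$ weight $w(u)$, and all other edges weight zero. Let $D(e)$ be the largest weight of a downward path starting with $e$. If $e$ is a top edge, every such path is covered by members of $U$ of total cost at most $D(e)$.

The value $D(e)$ is the weight of $e$ plus the largest $D$-value of an edge directly below it, if there is one. Summing over $e$ gives
$$\sum_{v\text{ not a leaf}}\Big(\sum_{e\text{ child edge of }v}D(e)-\max_{e\text{ child edge of }v}D(e)\Big)\le w(U).$$

At each non-root vertex $v$, order the child edges as $e_{v,1},e_{v,2},\dots$. The edge continuing a path of $U$, if any, comes first. The others follow in nonincreasing order of $D$. Put $d_i=\sum_vD(e_{v,i})$, where missing terms are zero. The maximum at $v$ occurs among the first two edges, so $\sum_{i\ge3}d_i\le\gamma\tau$.

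Choose $\Delta$ with $\sum_{i=3}^\Delta1/i\ge K_0\gamma^2/\varepsilon$. Let $i\in\{3,\dots,\Delta\}$ minimize $i\,d_i$. Then
$$iK_0\gamma\,d_i\le\varepsilon\tau.$$

Call an edge *free* if it hangs from the root or has position at least $i$ in its order. Otherwise call it *fixed*. Free edges are top edges. For each vertex with free child edges, form one part from those edges and all edges reached from them by descending along fixed edges. These parts partition $E(T')$ and give $\Delta$-bounded instances.

Take a cheapest cover of $T'$ with load at most $K_0$. At a non-root vertex $v$, at most $iK_0$ pieces contain the parent edge or a fixed child edge. From each of them, delete the free child edges of $v$ and everything below those edges. For one piece, this removes at most $\gamma$ downward paths. Each can be covered again by members of $U$ at cost at most $D(e_{v,i})$.

Over all $v$, the repairs cost at most $iK_0\gamma\,d_i$ and add at most one to each load. Now no piece contains both a free child edge of a vertex and that vertex's parent edge or a fixed child edge. Pieces are connected, so each lies in a single part. ∎

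## 4. A normal form

In Sections 4–6 the instance is $\Delta$-bounded.

A *block* consists of an edge at the root, called its *root edge*, and everything below that edge. The *colour* of a terminal is the block in which it sits. Terminals at the root get one additional colour.

A piece is **local** if $H$ lies in one block. For $d\in\{2,3\}$, it is a **$d$-spider** if:

- $Q$ has a designated centre of degree $d$;
- each of the $d$ branches at the centre has all its leaves in one block, and these $d$ blocks are distinct;
- $H$ contains the root edges of these blocks.

A cover is *normal* if it consists of local pieces and spiders.

**Lemma 4.** A cover with load at most $K'$ can be turned into a normal cover with load at most $\gamma K'$ and no greater cost.

*Proof.* Call a set of terminals *mixed* if it has at least two colours. The span of a tree with a mixed leaf set is the union of the root paths of its leaves.

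Let $(H,Q)$ be non-local. Then its leaf set is mixed, and $H$ is closed upwards. Make every non-leaf of $Q$ have degree three, by suppressing nodes and inserting zero-cost edges. While some edge has a mixed leaf set on both sides, delete it, suppress its ends, and continue in both resulting trees.

This gives at most $\gamma$ trees $Q_j$. All have mixed leaf sets, so their spans together contain $H$. In each $Q_j$, every edge has a monochromatic side.

If some edge of $Q_j$ has two monochromatic sides, subdivide it by a copy of one end, and let the new node be the centre. Otherwise direct each edge away from its monochromatic side, and let the centre be a sink. A sink is not a leaf, so it has three monochromatic branches. Their colours are distinct, since otherwise one of its edges would have two monochromatic sides.

Put $H_j=H\cap\operatorname{span}(Q_j)$, which is closed upwards. Discard $(H_j,Q_j)$ if $H_j$ is empty. If $H_j$ meets one block, the piece is local. Otherwise delete any branch whose colour is not a block met by $H_j$, which leaves a spider. ∎

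Equip each local piece and spider with a depth-first tour of $Q$, starting at the centre in the case of a spider. The tour is part of the description of the piece. Cutting it at the leaves gives the **tour paths**, each running from one leaf to the cyclically next. Every edge of $Q$ lies on exactly two tour paths. Because the tour is closed, we have:

> **(T)** For every $e\in\operatorname{span}(Q)$, some tour path starts at a leaf below $e$ and ends at a leaf not below $e$.

The **core** of a spider is the union of the paths from its centre to the first leaf of each branch. For a core edge, the two tour paths through it start in different branches. For any other edge, both start in the branch containing that edge.

Let $\kappa(\pi)$ be the cost of the core. Local pieces have an empty core.

Set $K=\gamma(K_0+1)$. For the analysis, fix any normal cover $\mathcal F$ with load at most $K$, and put
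$$C=\sum_{\pi\in\mathcal F}\kappa(\pi),\qquad I=c(\mathcal F)-C.$$
Neither algorithm below needs to know $\mathcal F$.

## 5. The matching algorithm

**Proposition 5.** A feasible solution of cost at most $2I+C$ can be found in polynomial time.

*Proof.* A *fork* consists of a vertex of $V$ and shortest paths, its *legs*, to two or three terminals in distinct blocks. Its cost is the sum of the leg lengths. It covers the root paths of its terminals. We compute a cheapest family of forks and vertical paths covering the tree in this way.

*Cost.* A tour path from $r$ to $r'$ pays for the vertical path from $r$ to the lowest common ancestor of $r$ and $r'$. By (T), a local piece $\pi$ can therefore be replaced by vertical paths of total cost at most $2c(\pi)$.

Now consider a branch of a spider, with leaves $r_1,\dots,r_m$ in tour order. Use the vertical paths given by the tour paths from $r_j$ to $r_{j+1}$ for $j<m$, together with a leg from the centre to $r_m$. Their cost is at most twice that of the branch, minus the cost of its core path. The legs from the different branches form a fork.

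For a tree edge $e$ above some leaf of the branch, take the largest $j$ with $r_j$ below $e$. If $j=m$, the fork covers $e$. Otherwise the $j$th vertical path does. So the spider is replaced at cost at most $2c(\pi)-\kappa(\pi)$. The total over $\mathcal F$ is at most $2I+C$.

*Computation.* We use the following consequence of the theorem of Shao and Živný [SZ]. A minimum-weight subgraph with a prescribed set of allowed degrees at each vertex can be found in polynomial time, provided each set is an interval, $\{0,2\}$, or $\{0,2,3\}$.

Let $n$ be the number of tree edges. An inclusion-minimal solution covers each edge at most $n$ times. Introduce a $0/1$ variable for every vertical path of finite cost and for every leg of every fork. Add $n$ slack $0/1$ variables of cost zero for each tree edge. Regard a leg as the root path of its terminal. Require that no fork has exactly one chosen leg, and that for every tree edge $e$,
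$$\#\{\text{chosen paths and legs containing }e\}-\#\{\text{chosen slacks of }e\}=1.$$

For every non-root vertex, subtract the equations of its child edges from that of its parent edge. This gives an equivalent system indexed by the non-root vertices.

A leg now occurs with coefficient $+1$ at the vertex where its terminal sits and in its fork constraint, and nowhere else. A path or slack occurs only at its two end vertices, with coefficients $+1$ and $-1$. If one end is the root, put the missing occurrence into a vacuous constraint for the root.

Build a graph with one vertex per constraint. Each leg becomes an edge. Every other variable $z$ becomes a path of two edges through a new vertex of required degree one. These two edges represent $z$ and $1-z$, and the first carries the cost of $z$. Increase each right-hand side by the number of negative terms in its equation. All constraints are now degree constraints of the permitted kinds. ∎

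## 6. The random-order algorithm

Put $\alpha=1.346$ and $\beta=1.434$.

**Proposition 6.** A feasible solution of cost at most $\alpha I+\beta C$ can be found in deterministic polynomial time.

### 6.1 The linear program

An *interface* of a block $b$ is a set $Z$ of at most $K$ two-spiders that meet $b$. For another block $a$, let $Z[a]$ be the set of members of $Z$ that meet $a$. There are polynomially many interfaces.

Let $\iota_b(Z)$ be the minimum cost of a family of local pieces in $b$ that has load at most $K$ and contains every edge of $b$ missed by $Z$. Fix a minimizer, and let $S_b(Z)$ be its union with $Z$.

A minimizer is found by dynamic programming. The state of an edge is the set of at most $K$ chosen local pieces containing it. This set must be nonempty if $Z$ misses the edge. Adjacent edges must agree on every piece containing both. Since pieces are connected, consistent states describe a family of pieces, and we charge each piece at one fixed edge of its $H$. Each vertex has at most $\Delta+1$ incident edges in the block, so their states can be enumerated in polynomial time.

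Define $\hat c(\pi)=\beta\kappa(\pi)+\alpha\,(c(\pi)-\kappa(\pi))$. Our linear program chooses a probability distribution $\lambda_b$ on the interfaces of each block $b$, subject to:

> For all $a\ne b$, the distribution of $Z[a]$ for $Z\sim\lambda_b$ equals the distribution of $Z[b]$ for $Z\sim\lambda_a$.

It minimizes
$$\sum_b\ \mathbb E_{Z\sim\lambda_b}\Big[\alpha\,\iota_b(Z)+\tfrac12\sum_{\pi\in Z}\hat c(\pi)\Big].\tag{5}$$
This program has polynomial size.

**Lemma 7.** The optimum of (5) is at most $\alpha I+\beta C$.

*Proof.* A three-spider gives three two-spiders, each obtained by deleting one branch and the corresponding part of $H$. We keep the tour order within each branch.

Let the random interface of $b$ contain all two-spiders of $\mathcal F$ that meet $b$. For each three-spider of $\mathcal F$ meeting $b$, independently add one of its two derived two-spiders that meet $b$, chosen uniformly.

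For blocks $a$ and $b$, each three-spider meeting both contributes its $a$–$b$ two-spider independently with probability $1/2$. This holds from either side, so the constraints are satisfied.

The local pieces of $\mathcal F$ complete every sampled interface. Each derived two-spider contributes at most half its $\hat c$-value to (5), and each branch belongs to two of them. So the objective is at most $\sum_{\pi\in\mathcal F}\hat c(\pi)=\alpha I+\beta C$. ∎

From now on, $\lambda$ is an optimal solution.

### 6.2 Labels and moves

The *players* are the blocks, together with one dummy player $\bar b$ for each block $b$.

In each $S_b(Z)$, choose for every edge of $b$ an *owner*: a piece of $S_b(Z)$ containing it. Label the pieces and edges by players other than $b$, as follows.

- A two-spider is labelled by its other block.
- A local piece containing the root edge of $b$ is labelled $\bar b$.
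- Any other local piece gets the label of the edge directly above its highest vertex.
- An edge gets the label of its owner.

The recursion moves strictly upwards, so the labels are well defined. Following it from an edge to the root shows:

> **(L)** If an edge has label $a$, the pieces with label $a$ contain its whole root path.

Each player makes a random *move*, independently of the other players. A move *offers* some pieces and *touches* some tree edges.

- **A block $a$** draws $Z\sim\lambda_a$. It offers $S_a(Z)$ and touches all edges of $a$. In addition, for each block $b\ne a$, it independently draws $Z'\sim\lambda_b$ conditioned on $Z'[a]=Z[b]$. It offers the local pieces labelled $a$ in $S_b(Z')$ and touches the edges labelled $a$ there.
- **A dummy $\bar b$** draws $Z'\sim\lambda_b$. It offers the pieces and touches the edges labelled $\bar b$ in $S_b(Z')$.

In the first case, the spiders labelled $a$ in $S_b(Z')$ are already offered as members of $Z$. So, by (L), the pieces offered in a move contain the root path of every edge it touches.

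By the LP constraints, each $Z'$ has unconditional distribution $\lambda_b$. Every edge and every piece of $S_b(Z')$ has exactly one label. This has two consequences.

First, for every edge $e$ of $b$,
$$\sum_{a\ne b}\Pr[a\text{ touches }e]=1,\tag{6}$$
where the sum is over players.

Second, for a piece $\pi$ meeting $b$, let $x_\pi=\Pr_{Z\sim\lambda_b}[\pi\in S_b(Z)]$. For a two-spider, both of its blocks give the same value. Then
$$\Pr[b\text{ offers }\pi]=x_\pi,\qquad\sum_{a\ne b}\Pr[a\text{ offers }\pi]=x_\pi.\tag{7}$$
The value of (5) is $\sum_\pi x_\pi\hat c(\pi)$.

### 6.3 Buying links

The **witness** of a tour path is the tree edge directly above the vertex where its starting leaf sits. There is one exception: if the piece is local in $b$ and that leaf does not have colour $b$, the witness is the root edge of $b$.

> Give the players independent uniform times in $[0,1]$, and process them in time order. For each offered piece, buy the union of those tour paths whose witnesses have not been touched by an earlier player.

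**Feasibility.** We show by induction that, after each turn, the links bought cover the root paths of all touched edges.

Let $e$ be on the root path of an edge touched in this turn. Some offered piece contains $e$. Take a tour path of that piece as in (T). Its witness $f$ satisfies $e\succeq f$. If $f$ was touched earlier, $e$ is already covered. Otherwise the tour path is bought, and it covers $e$.

Every block touches all its own edges, so the final solution is feasible.

**Expected cost.** We need the following inequalities, proved in Section 7.

**Lemma 8.** Let $p_i,q_i,r_i\in[0,1]$ be finitely many numbers with $r_i\le p_i+q_i$. Suppose $\mu=\sum p_i\le1$ and $\nu=\sum q_i\le1$. Put
$$A(s)=\prod_i(1-sp_i),\qquad B(s)=\prod_i(1-sq_i),\qquad J(s)=\prod_i(1-sr_i).$$

(a) If $\mu=\nu=1$, then
$$\int_0^1(A+B-J)\,ds\le2e^{-1/2}-e^{-1}<0.846.$$

(b) In general,
$$\int_0^1\big[2(1-s)(A+B-J)+s\mu A+s\nu B\big]\,ds\le\frac{3-e^{-2}}2+\frac1{720}<1.434.$$

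Fix a piece $\pi=(H,Q)$ and an edge $g$ of $Q$. Let $e$ and $f$ be the witnesses of the two tour paths through $g$. When $\pi$ is offered, $g$ is bought unless both $e$ and $f$ were touched earlier.

For a player $i$, let $p_i$, $q_i$ and $r_i$ be the probabilities that its move touches $e$, touches $f$, and touches at least one of them. For a given set of players, $A(s)+B(s)-J(s)$ is the probability that they leave at least one of $e,f$ untouched before time $s$. Whether a player offers $\pi$ is independent of all times and of all other moves.

*Case 1: $g$ is not a core edge.* Then $e$ and $f$ lie in the same block $b$. Take the products over all players other than $b$. By (6), $\mu=\nu=1$.

If $b$ offers $\pi$, Lemma 8(a) shows that $g$ is bought with probability at most $0.846$. If another player offers $\pi$, then $g$ can be bought only when that player precedes $b$, which has probability $1/2$. By (7), the expected number of purchases of $g$ is at most $\alpha x_\pi$.

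*Case 2: $g$ is a core edge.* Then $e$ and $f$ lie in the two different blocks of $\pi$, say $a$ and $b$ respectively. Only $a$ and $b$ offer $\pi$, each with probability $x_\pi$. Take the products over all players other than $a$ and $b$. By (6),
$$\mu=\Pr[b\text{ does not touch }e],\qquad\nu=\Pr[a\text{ does not touch }f].$$

Suppose $a$ offers $\pi$ at time $s$.

- With probability $1-s$, player $b$ comes later. Then $g$ is bought with probability $A+B-J$.
- With probability $s$, player $b$ comes earlier and has touched $f$. Then $g$ is bought exactly when $e$ is untouched, which has probability $\mu A$.

Add the symmetric expression for $b$ and integrate over $s$. By Lemma 8(b), the expected number of purchases of $g$ is at most $\beta x_\pi$.

Together with Lemma 7, the two cases bound the expected total of all purchases by
$$\sum_\pi x_\pi\hat c(\pi)\le\alpha I+\beta C.$$

**Derandomization.** In a block's move, the draw for $b$ has no effect if $Z[b]=\emptyset$. So a move is described by at most $K+1$ interfaces and has polynomially many outcomes.

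Use conditional expectations to fix the moves one at a time, and then the order one player at a time. At each stage, the expected total is a polynomial-size sum. Each term is an edge cost, times an offering probability, times an integral of the form $\int_0^1(A+B-J)$. Here each of $A,B,J$ is an explicit product of linear factors, or is zero if the fixed initial part of the order has touched a relevant witness. These integrals can be computed exactly in polynomial time.

This proves Proposition 6, given Lemma 8. ∎

## 7. Proof of Lemma 8

**A convex sequence.** For integers $n\ge0$, let
$$h(n)=\int_0^1\big[2(1-s/2)^n-(1-s)^n\big]\,ds=\frac{3-2^{1-n}}{n+1}.$$
Its first values are $1,\ 1,\ 5/6,\ 11/16$. Its second difference is
$$h(n)-2h(n+1)+h(n+2)=4\int_0^{1/2}u^2(1-u)^n\,du-\int_0^1u^2(1-u)^n\,du.$$
The share of the last integral coming from $[0,1/2]$ equals $5/16$ for $n=1$ and increases with $n$. Hence $h$ is convex on $n\ge1$.

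Let $\Pi_t$ be a Poisson variable of mean $t$. If $N$ is a sum of independent Bernoulli variables with $\mathbb EN=t$, then every bounded convex sequence $\psi$ satisfies
$$\mathbb E\psi(N)\le\mathbb E\psi(\Pi_t).\tag{8}$$
To see this, replace the Bernoulli variables by Poisson variables one at a time, using $\psi(j+n)\ge\psi(j)+n(\psi(j+1)-\psi(j))$.

Finally, put
$$\varphi(t)=\mathbb E\,h(1+\Pi_t)=\int_0^1\big[(2-s)e^{-ts/2}-(1-s)e^{-ts}\big]\,ds.$$
Then $\varphi(1)=2e^{-1/2}-e^{-1}=0.8451\ldots$ and $\varphi(2)=(3-e^{-2})/4$.

**Symmetrization when $\mu=\nu=1$.** For $s<1$, the function $F(p)=\prod_i(1-sp_i)$ is concave on the probability simplex. Indeed, take a direction $d$ with $\sum d_i=0$, and put $z_i=sd_i/(1-sp_i)$. The second derivative in this direction is
$$F(p)\Big[\big(\textstyle\sum_i z_i\big)^2-\sum_i z_i^2\Big].$$
Since $\sum z_i(1-sp_i)=0$, we have $\sum z_i=s\sum p_iz_i$. The bracket is therefore nonpositive by Cauchy–Schwarz. It follows that
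$$A+B\le2\prod_i\big(1-s(p_i+q_i)/2\big).$$

Take the numbers $p_i+q_i$, and split any that exceeds $1$ into $1$ and the remainder. This gives numbers $y_j\in[0,1]$ with sum $2$. Because $1-x-y\le(1-x)(1-y)$ for $x,y\ge0$, and $r_i\le\min(1,p_i+q_i)$, we obtain
$$A+B\le2\prod_j(1-sy_j/2),\qquad J\ge\prod_j(1-sy_j).$$
Let $N$ be a sum of independent Bernoulli variables with means $y_j$. Then $\mathbb EN=2$ and
$$A+B\le2\,\mathbb E(1-s/2)^N,\qquad J\ge\mathbb E(1-s)^N.\tag{9}$$

**Part (a).** By (9), it suffices to show $\mathbb E\,h(N)\le\varphi(1)$. We follow an argument of Hoeffding [H]. Among vectors $y$ of the given length, with entries in $[0,1]$ and sum $2$, choose a maximizer of $\mathbb E\,h(N)$ with the fewest fractional entries.

With $y_i+y_j$ and all other entries fixed, the objective is affine in $y_iy_j$. If two fractional entries differed, their product could move in both directions, so the objective would be constant in it. We could then move them apart until one became integral, a contradiction. Hence all fractional entries are equal.

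If some entry equals $1$, then (8), applied to $n\mapsto h(n+1)$, gives $\mathbb E\,h(N)\le\varphi(1)$.

Otherwise $N$ is binomial with parameters $m\ge3$ and $2/m$. For $m=3$, direct evaluation gives $\mathbb E\,h(N)=5/6<\varphi(1)$. For $m\ge4$, we have $\Pr[N=0]=(1-2/m)^m\ge1/16$. Increasing $h(0)$ by $1/6$ makes the sequence convex on all $n\ge0$, so (8) gives
$$\mathbb E\,h(N)\le\mathbb E\,h(\Pi_2)+\frac{e^{-2}}6-\frac1{96}
=2(1-e^{-1})-\frac{1-e^{-2}}2+\frac{e^{-2}}6-\frac1{96}.$$
This is less than $0.8441$, and hence less than $\varphi(1)$.

**Part (b).** Denote the integral by $M$. If $\mu=\nu=1$, its integrand is $(2-s)(A+B)-2(1-s)J$. By (9) and (8),
$$M\le2\,\mathbb E\,h(N+1)\le2\varphi(2)=\frac{3-e^{-2}}2.$$

In general, append an index with $p=r=1-\mu$ and $q=0$. This raises $\mu$ to $1$ and multiplies both $A$ and $J$ by $1-s(1-\mu)$. The new integral $M'$ satisfies
$$M'-M=(1-\mu)\int_0^1s(1-s)(2J-A)\,ds.$$

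We have $A\le e^{-s\mu}\le1-s\mu+s^2\mu^2/2$. We also have $J\ge(1-s)(1-s\mu)$. Indeed, $\sum r_i\le1+\mu$, and moving two of the $r_i$ apart within $[0,1]$, with their sum fixed, cannot increase $J$. Integrating these bounds gives
$$M'-M\ge(1-\mu)\Big[\Big(\frac16-\frac\mu{15}\Big)-\Big(\frac16-\frac\mu{12}+\frac{\mu^2}{40}\Big)\Big]
=-\frac{\mu(1-\mu)(3\mu-2)}{120}\ge-\frac1{1440}.$$
The last step uses $(1-\mu)(3\mu-2)\le1/12$.

Now raise $\nu$ to $1$ in the same way. We conclude that $M\le2\varphi(2)+1/720$. ∎

## 8. Proof of Theorem 1

Compute the list of Lemma 2. For each $Y$ in it:

1. Buy the accompanying links that cover $Y$.
2. Decompose $T/Y$ into the instances $T_j$ of Lemma 3.
3. On each $T_j$, run the algorithms of Propositions 5 and 6, and keep the cheaper solution.

For every $Y$, the union of these link sets is feasible. Return the cheapest such union.

By Lemma 4, each $T_j$ has a normal cover with load at most $K$ and cost $I+C\le\tau_{K_0+1}(T_j)$. The solution kept for $T_j$ therefore costs at most
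$$0.919\,(1.346\,I+1.434\,C)+0.081\,(2I+C)\le1.399\,(I+C).$$

For the good set $Y$ of Lemma 2, Lemma 3 gives $\sum_j\tau_{K_0+1}(T_j)\le(1+2\varepsilon)\tau$. By (1) and $\varepsilon=10^{-4}$, the returned solution costs at most
$$\big(\varepsilon+1.399\,(1+2\varepsilon)\big)(1+\varepsilon)\,\mathrm{OPT}\le\tfrac75\,\mathrm{OPT}.$$
Every step is deterministic and runs in polynomial time. ∎
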